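\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Mer}{\operatorname{Mer}}
\newcommand{\pr}{\operatorname{pr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{Meromorphic parametrizations of rationally connected fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study rationally connected varieties over the field of meromorphic functions on a Stein manifold $S$ of any dimension. We show that an $m$-dimensional such variety with one rational point is dominated over $S$ by a meromorphic map from $S\times\CC^m$. No hypothesis is made on the degenerate fibers. The rational points are then Zariski dense and satisfy weak approximation at points outside a hypersurface of $S$. They also satisfy Runge approximation within an $R$-equivalence class. As an application, a single formula, entire in the coefficients, parameterizes the general Fano hypersurface of given degree through a given point.
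\end{abstract}

\section{Introduction}

Suppose we know one solution of a polynomial equation. Can we produce others from it? Can we produce almost all of them, by a formula depending on free parameters? For a quadric we project from the point, and for a cubic we draw tangent lines. No such construction is known for a general Fano hypersurface of high degree, even though it is covered by rational curves.

This problem is one reason to study spaces of rational curves. A parameterization that varies with the equation is essentially a way of choosing, in families, rational curves through the given point. The spaces of these curves are large, and by the work of Riedl and Yang \cite{RY} their dimensions are known for most Fano hypersurfaces. The difficulty is to make the choice. A curve through the point can always be found after a finite extension of the field of coefficients, but then it comes with all of its conjugates.

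Here we show that the choice can be made if meromorphic functions are allowed in place of rational functions. The result holds for every family of rationally connected varieties with a section over a Stein manifold. Our maps are obtained by an infinite process, and we do not prove that they can be taken to be algebraic.

\section{Previous work on Parameterizations}

Throughout, rationally connected means geometrically rationally connected. Smooth Fano varieties in characteristic $0$, and in particular smooth hypersurfaces of degree $d\leq n$ in $\PP^n$, have this property \cite{Campana,KMM}. The following well-known question frames the discussion.

\begin{question}
\label{mainQuestion}
Let $X$ be a smooth projective rationally connected variety over a field $k$ of characteristic $0$, with $X(k)\neq\emptyset$. Is $X$ unirational over $k$? Is $X(k)$ at least Zariski dense?
\end{question}

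For cubic hypersurfaces the answer is yes, by work of Segre and Koll\'ar \cite{KollarCubic}. Over $\CC$, smooth hypersurfaces are unirational when $n$ is very large compared with $d$ \cite{HMP}; Beheshti and Riedl \cite{BR} show that $n\geq 2^{d!}$ suffices. Maguire \cite{Maguire} has announced that rational connectedness and unirationality coincide in characteristic $0$. We have not verified that claim and make no use of it.

Density is known over two kinds of fields. The first is the function field of a complex curve, by Koll\'ar--Miyaoka--Mori \cite{KMM2}. In this case Hassett and Tschinkel \cite{HT} prove weak approximation at places of good reduction. The second is a \emph{large} field, one over which every smooth curve with a rational point has infinitely many. This case is due to Koll\'ar \cite{KollarLocal}. In the analytic category, Campana and Winkelmann \cite{CW} construct dense entire curves in rationally connected manifolds. Runge approximation for maps and sections with one-dimensional source is studied by Gournay \cite{Gournay} and Benoist--Wittenberg \cite{BW}.

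We consider the field $\Mer(S)$ of meromorphic functions on a connected Stein manifold $S$. It need not be large: by Picard's theorem, a curve of genus $2$ over $\CC$ acquires no new points over $\Mer(\CC^k)$. The main case of interest is that of a degenerating family over a base of dimension at least $2$. A \emph{model} of a variety $X\subset\PP^n$ over $\Mer(S)$ is the subspace $\XX\subset S\times\PP^n$ cut out by generators of its ideal with coefficients in $\OO(S)$. Any two models agree outside a hypersurface of $S$.

\begin{theorem}
\label{mainTheorem}
Let $X\subset\PP^n$ be a smooth projective rationally connected variety of dimension $m\geq 1$ over $\Mer(S)$ with a rational point $x$, and let $\XX$ be a model. Then there are a nonzero $h\in\OO(S)$ and a holomorphic map $Y:S\times\CC^m\to\CC^{n+1}$ such that
\[ f(s,t)=(s,[Y(s,t)]) \]
is a meromorphic map to $\XX$ with the following property. Every point of $\XX$ lying over $\{h\neq0\}$ is the image of a point at which $Y\neq0$ and $f$ is a local biholomorphism.
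\end{theorem}

\begin{corollary}
\label{densityCor}
In the situation of Theorem \ref{mainTheorem}:
\begin{enumerate}
\item The function field of $X$ embeds in $\Mer(S\times\CC^m)$ over $\Mer(S)$.
\item The set $X(\Mer(S))$ is Zariski dense in $X$.
\item Let $\{s_i\}$ be a closed discrete subset of $S$ with $h(s_i)\neq0$. Any finite jets of sections of $\XX$ at the $s_i$ are realized by one point of $X(\Mer(S))$.
\end{enumerate}
\end{corollary}

\begin{corollary}
\label{hypersurfaceCor}
Let $2\leq d\leq n$, and let $S$ be the vector space of forms of degree $d$ on $\PP^n$ vanishing at a fixed point. There are entire functions $Y_0,\ldots,Y_n$ on $S\times\CC^{n-1}$ with
\[ F\big(Y_0(F,t),\ldots,Y_n(F,t)\big)=0 \quad\text{for all } F \text{ and } t, \]
such that, for general $F$, every point of $V(F)$ has the form $[Y(F,t)]$.
\end{corollary}

The same method gives a Runge theorem. A \emph{Stein compact} in $S$ will mean a compact, semianalytic, $\OO(S)$-convex subset $K$. We write $\OO(K)$ for the ring of germs of holomorphic functions along $K$, and $\Mer(K)$ for its total ring of fractions. Recall that two $k$-points are \emph{$R$-equivalent} if they are joined by a chain of maps from $\PP^1_k$ linked at $k$-points.

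\begin{theorem}
\label{rungeTheorem}
Let $X$ and $x$ be as in Theorem \ref{mainTheorem}, and let $K\subset S$ be a Stein compact. Suppose $y\in X(\Mer(K))$ is $R$-equivalent to $x$ over each connected component of $K$. Then $y$ has a vector of homogeneous coordinates in $\OO(K)^{n+1}$ which is a uniform limit on $K$ of vectors in $\OO(S)^{n+1}$ representing points of $X(\Mer(S))$.
\end{theorem}

The idea of the proof is to carry along with a section over $K$ a family of rational curves joining it to $x$. We approximate this family by one that is algebraic over a larger compact set $L$. We then attach all of its conjugates to a handle and smooth the resulting comb. The smoothed curve is single-valued over $L$, and over $K$ it still passes close to the original section. Repeating this along an exhaustion of $S$ gives the result.

Smoothing a comb with conjugate teeth is Koll\'ar's idea \cite{KollarLocal}. The use of Popescu's theorem for approximation on Stein compacts follows Lempert \cite{Lempert}, and gluing by letting the parameters of a family vary is familiar from Gromov's sprays \cite{Gromov}. What we add is a smoothing that stays holomorphic where conjugate teeth collide or degenerate. It also keeps the one tooth we care about from shrinking, and this is what makes the iteration converge.

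We first collect some background. We then construct the handle, introduce movable families and prove the gluing statement. Finally we deduce the theorems.

\section{Background for Stein Compacts}

We use Cartan's Theorems A and B and the Oka--Weil theorem freely; see \cite{Forstneric}. The field $\Mer(S)$ is the fraction field of $\OO(S)$, and every compact subset of $S$ lies in a connected Stein compact. For a Stein compact $K$, the ring $\OO(K)$ is Noetherian \cite{Frisch} and excellent \cite{Bingener}. Its maximal ideals correspond to the points of $K$, and its completed local rings there are those of $S$.

\begin{lemma}
\label{popescu}
Let $K\subset L$ be Stein compacts and let $R=\OO(L)[\xi_1,\ldots,\xi_m]$. Regard $K\times0$ as a Stein compact in $S\times\CC^m$. Then every $R$-algebra map from a finitely presented $R$-algebra to $\OO(K\times0)$ factors through an algebra
\[ C=R[y_1,\ldots,y_a,z_1,\ldots,z_b]/(P_1,\ldots,P_b) \]
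in which $\det(\partial P/\partial z)$ is invertible.
\end{lemma}
\begin{proof}
Let $\mathfrak n$ be a maximal ideal of $T=\OO(K\times0)$, lying over $\mathfrak m\subset R$. The composition $R_{\mathfrak m}\to T_{\mathfrak n}\to\widehat{T_{\mathfrak n}}=\widehat{R_{\mathfrak m}}$ is regular by excellence, and its second arrow is faithfully flat. Hence $R\to T$ is regular \cite[Theorem 32.1]{Matsumura}. By Popescu's theorem, the target of a regular map of Noetherian rings is a filtered colimit of algebras of the displayed form \cite[Tags 07GC and 07CI]{Stacks}.
\end{proof}

The next lemma is a form of Eisenstein's theorem on the denominators of algebraic power series.

\begin{lemma}
\label{eisenstein}
Let $B$ be a normal complex space, and let $w\in\OO(B)$ be nonzero on every component. Let $C$ be an \'etale algebra over $\OO(B)[1/w][\tau_1,\ldots,\tau_r]$, with an $\OO(B)[1/w]$-point over $\tau=0$. If $\varphi(\tau)$ is the Taylor series of an element of $C$ at this point, then for all large $k$ the series $w^k\varphi(w^k\tau)$ defines a holomorphic function near $B\times0$.
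\end{lemma}
\begin{proof}
Present $C$ by variables $y$ and the same number of equations, with invertible Jacobian \cite[Tag 00U9]{Stacks}. Subtract from $y$ its constant and linear terms in $\tau$, and multiply the equations by the inverse of the Jacobian matrix at the point. They become $y=P(\tau,y)$, where $P$ has order at least $2$. After replacing $(\tau,y)$ by $w^k(\tau,y)$ and dividing by $w^k$, the coefficients lie in $\OO(B)$ for $k$ large. The implicit function theorem gives convergence near $B\times0$. Every element of $C$ is a polynomial in $\tau$ and $y$, so the result follows.
\end{proof}

Recall that $\gamma:\PP^1\to X$ is \emph{free} if $\gamma^*T_X$ is globally generated, and \emph{very free} if it is ample. Over an algebraically closed field of characteristic $0$, a smooth projective rationally connected variety has very free curves with any prescribed values at $0$ and $\infty$ \cite[IV.3.9]{KollarBook}. The following is needed only for Theorem \ref{rungeTheorem}.

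\begin{theorem}[{Koll\'ar \cite[Theorem 23]{KollarSpec}}]
\label{kollarLarge}
On a smooth projective rationally connected variety over a large field $k$ of characteristic $0$, two $R$-equivalent points are images of $k$-points under a very free map $\PP^1_k\to X$.
\end{theorem}

For $K$ a connected Stein compact, $\Mer(K)$ is large. Indeed, apply Lemma \ref{eisenstein} to an \'etale coordinate $\tau$ at a point of a smooth curve, and substitute $\tau=w^k\epsilon$ for small $\epsilon\in\CC$.

\section{Curves near a constant curve}
\label{handleSection}

Fix $X$ and $x$ as in Theorem \ref{mainTheorem}. Choose coordinates over $\Mer(S)$ so that $x$ is the origin of $\Aff^n=\{z_0\neq0\}$ and $T_xX$ is spanned by the first $m$ axes. Let $\pr:\Aff^n\to\Aff^m$ be the projection. Let $F_1,\ldots,F_l$ be homogeneous generators of the ideal of $X$ with coefficients in $\OO(S)$, defining a model $\XX$.

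\begin{definition}
A \emph{based curve} of degree $e$ over $s\in S$ is a vector $G=(q,g)\in\CC[v]\times\CC[v]^n$ such that $q$ is monic of degree $e$, $\deg g\leq e$, and $F_i(s,q,g)=0$ for all $i$. We write $G(v)\in\CC^{n+1}$ for its value at $v$, and $\overline G=g/q$ for the associated rational function.
\end{definition}

We allow $q$ and $g$ to have common zeros. Based curves are the points of an affine scheme $Q_e$ of finite presentation over $\OO(S)$, and $\overline G(\infty)$ is the coefficient of $v^e$ in $g$.

For a scalar $\beta$, \emph{shrinking by $\beta$} replaces $G(v)$ with $\beta^eG(v/\beta)$. This multiplies the coefficient of $v^{e-j}$ by $\beta^j$.

\begin{proposition}
\label{adapted}
After rescaling the coordinates on $\Aff^n$ by a nonzero element of $\OO(S)$ and choosing the $F_i$ suitably, the following hold.
\begin{enumerate}
\item[(A)] Near $S\times0\subset S\times\CC^n$, the space $\XX$ consists of the points $(s,\theta(s,\xi))$, where $\theta$ is holomorphic near $S\times0\subset S\times\CC^m$, $\theta(s,0)=0$, and $\pr\theta(s,\xi)=\xi$.
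\item[(B)] There is a based curve $\Pi(s,\xi,a)$ over $s$, holomorphic near $S\times0\subset S\times\CC^m\times\CC^m$, with
\[ \overline\Pi(s,0,0)\equiv0,\qquad \pr\overline\Pi(s,\xi,a)(v)=\xi+a/v+O(v^{-2}). \]
\end{enumerate}
\end{proposition}
\begin{proof}
We first work over the field $k=\Mer(S)$. The deformations of a very free curve $\gamma$ fixing $\gamma(0)=x$ have derivatives $\gamma'(0)$ dense in $T_xX$. So over a finite extension $k'$ of $k$ there are $m$ free curves with $\gamma(0)=x$ and independent derivatives. Attach them to $\{x\}\times\PP^1$ at $m$ distinct closed points of $\Aff^1_k$ with residue field $k'$. This comb is a $k$-point $o$ of a Kontsevich space $\overline{\MM}_{0,0}(X\times\PP^1,(e_0,1))$.

The comb has no automorphisms, since each tooth is unramified at its node. The pullback of the tangent bundle is globally generated on each component, so it has no $H^1$. Thus the Kontsevich space is smooth at $o$, and the nodes can be smoothed independently \cite{FP}.

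There is a morphism from this space to the space of tuples of polynomials up to scale, which replaces each vertical component by a common zero (\cite{Givental}, \cite[Lemma 2.6]{LLY}). Near $o$ it gives a morphism to $Q_{e_0}$, and $g=0$ at $o$. Define functions $\xi$ and $a$ near $o$ by $\pr(g/q)=\xi+a/v+\cdots$.

We claim that $(\xi,a)$ is a submersion at $o$. Over $\overline k$, let $\gamma_j$ be the tooth attached at $v=c_j$. In a first-order deformation, the domain near this node has equation $\mu\nu=t_j\epsilon$, where $\mu=v-c_j$ on the handle and $\nu$ is the coordinate on the tooth. The map there is $\gamma_j(\nu)$ plus $\epsilon$ times a regular function. Hence the first-order variation of $g/q$ is
\[ \dot\xi+\sum_j\frac{t_j\gamma_j'(0)}{v-c_j}, \]
a function with values in $T_xX$. The $t_j$ are arbitrary, so $\dot a=\sum t_j\gamma_j'(0)$ is arbitrary. Since the teeth are free, we can also move $x$ in any direction with all $t_j=0$. This proves the claim.

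Pass to a subvariety through $o$ on which $(\xi,a)$ is \'etale, and let $\Pi=(q,g)$ be the resulting Taylor series in $(\xi,a)$. Write $q_j$ and $g_j$ for the coefficients of $v^{e_0-j}$. The linear part of $g_j$ has the form $A_j\xi+B_ja$, where $A_0$ and $B_1$ are the inclusion of $\Aff^m$ in $\Aff^n$ and $B_0=0$. Shrink by $\beta\in\OO(S)$ and use $\beta a$ as the new coordinate $a$. The linear parts become $\beta^jA_j\xi+\beta^{j-1}B_ja$. For suitable $\beta\neq0$, these linear parts and the constant terms of the $q_j$ all have holomorphic coefficients.

By Lemma \ref{eisenstein}, there is a nonzero $w\in\OO(S)$ such that $w\Pi(w\xi,wa)$ is holomorphic near $S\times0$, and we may replace $w$ by any multiple. Rescale the coordinates on $\Aff^n$ by $w^3$. This replaces $q$ with $q(w^3\xi,w^3a)$ and $g$ with $w^{-3}g(w^3\xi,w^3a)$. The constant terms of $q$ and the linear part of $g$ do not change. The remaining terms form convergent holomorphic series, because $3i\geq i+1$ for $i\geq1$ and $3i-3\geq i+1$ for $i\geq2$. This gives (B).

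The ideal of $X\cap\Aff^n$ contains polynomials $E_j=z_j+(\text{order}\geq2)$ for $m<j\leq n$. If $w$ is sufficiently divisible, they have the same form with holomorphic coefficients after the rescaling. Include their homogenizations among the $F_i$, and let $\theta$ be the solution of $E=0$ given by the implicit function theorem. Its Taylor series parameterizes the formal neighborhood of $x$ in $X$, so every $F_i$ vanishes on it. This gives (A).
\end{proof}

We fix these coordinates from now on. Note that (A) and (B) persist when $S$ is replaced by $S\times\CC^m$. By (A), a point of a fiber of $\XX$ close to the origin is determined by its image under $\pr$.

The next corollary provides our handle. Its value at $\infty$ moves freely while its value at $0$ stays fixed.

\begin{corollary}
\label{handle}
Let $L\subset S$ be compact. There is a based curve $H(s,\xi)=(q_H,g_H)$ of degree $e_0$, holomorphic near $L\times0$, such that $\overline H(s,\xi)(\infty)=\theta(s,\xi)$, $\overline H(s,0)\equiv0$, $q_H$ does not vanish at $v=0$, and for small $v$
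\[ \pr\overline H(s,\xi)(v)=v\,J(s)\big(\xi+U(s,\xi,v)\big). \]
Here $J$ is an invertible holomorphic matrix, and $U$ is holomorphic with $U=O\big(|\xi|(|\xi|+|v|)\big)$.
\end{corollary}
\begin{proof}
Uniformly near $L$, the part of $\pr\overline\Pi$ linear in $(\xi,a)$ is $\xi+a/v+O(v^{-2})(\xi,a)$. For a large constant $v_0$, we can therefore solve $\pr\overline\Pi(s,\xi,a)(v_0)=0$ for $a=a(s,\xi)$. The linear part of the solution is $-v_0(1+O(1/v_0))\xi$. Set $H(s,\xi)(v)=\Pi(s,\xi,a(s,\xi))(v+v_0)$. Then $J=v_0^{-1}(1+O(1/v_0))$ is invertible, and the other statements follow from (A) and (B).
\end{proof}

\section{Movable and weakly movable families}

A family of curves is movable if it can follow its point at infinity as that point moves away from $x$. It is weakly movable if it can do so only within a radius that shrinks to zero along a hypersurface. We use these notions in place of freeness because they make sense when the curves acquire common zeros and the fibers degenerate.

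\begin{definition}
Let $\pi:B\to S$ be a holomorphic map from a normal complex space, and let $W\in\OO(B)$ be nonzero on every component. A \emph{weakly movable family of weight $W$} is a based curve $G(b,\xi)$ over $\pi(b)$, holomorphic near $B\times0\subset B\times\CC^m$, with
\[ \overline G(b,\xi)(\infty)=\theta\big(\pi(b),W(b)\xi\big). \]
Its \emph{end} is the vector $G^0(b)=G(b,0)(0)\in\CC^{n+1}$. When $B$ is a neighborhood of a compact set $K\subset S$ and $W=1$, we call $G$ a \emph{movable family over $K$}.
\end{definition}

Multiplying a family by $v+1$ raises its degree and does not change its end. Thus families over disjoint compact sets can always be combined into one family.

\begin{lemma}
\label{etaleMovable}
Let $\pi:B\to S$ and $w\in\OO(B)$ be as in the definition. Let $C$ be \'etale over $\OO(B)[1/w][\xi]$, with an $\OO(B)[1/w]$-point $o$ over $\xi=0$. Suppose $\GG\in Q_e(C)$ satisfies $\pr\overline\GG(\infty)=\xi$ and $\overline\GG_o(\infty)=0$. Then for large $k$ there is a weakly movable family of weight $w^k$ with end $w^{ke}\GG_o(0)$.
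\end{lemma}
\begin{proof}
Expand $\GG$ in $\xi$ at $o$. Its value at infinity solves the equations $E=0$, so it is the Taylor series of $\theta$. Substitute $w^k\xi$ for $\xi$ and shrink by $w^k$. The leading coefficient is $(1,\theta(w^k\xi))$, and the other coefficients are holomorphic by Lemma \ref{eisenstein}.
\end{proof}

We now come to the gluing statement. Let $\Omega\subset S$ be a connected open set, and let $\pi:B\to\Omega$ be a finite branched cover of degree $N$ with $B$ normal. For $c\in\OO(B)$, define
\[ \Phi(s,u)=\prod_{\pi(b)=s}(u-c(b)),\qquad D(b)=\frac{\partial\Phi}{\partial u}(\pi(b),c(b)), \]
where the product is taken with multiplicities.

\begin{proposition}
\label{gluing}
Suppose $D$ is nonzero on every component of $B$. Let $G$ be a weakly movable family of weight $W$ over $B$, and let $L\subset\Omega$ be compact. Then there is a movable family $\Gamma$ over $L$ such that, over a neighborhood of $L$,
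\[ \Gamma(\pi(b),0)(c(b))=\kappa(b)\,G^0(b)\qquad\text{on the set }\{WD\neq0\}, \]
where $\kappa$ is holomorphic and nowhere zero on that set.
\end{proposition}

The conclusion holds at $b$ even if other points of the same fiber collide or have $W=0$. This is essential for the application.

\begin{proof}
Let $e$ be the degree of $G$, and let $H$ be the handle of Corollary \ref{handle}. For small $\xi$ and $\nu$, write
\[ \pr\overline G(b,\xi)(1/\nu)=W(b)\xi+\nu V(b,\xi,\nu) \]
with $V$ holomorphic. We work over a small relatively compact neighborhood $\Omega'$ of $L$. There $c$, $W$, $D$ and $J^{\pm1}$ are bounded, and $G$, $H$, $U$, $V$ are defined and bounded on fixed polydiscs in their remaining small variables. All constants below are uniform on $\Omega'$.

Let $Z=\pi(\{WD=0\})$, a nowhere dense analytic set. We construct $\Gamma(s,\xi)$ for $s\in\Omega'\setminus Z$, and then extend it across $Z$.

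\emph{The pieces.} Let $b_1,\ldots,b_N$ be the points over $s$, and use the subscript $i$ for values at $b_i$. For a small $\epsilon>0$, put
\[ \rho_i=\epsilon W_iD_i,\qquad\lambda_i=\epsilon^2W_iD_i^2. \]
Since $D_i=\prod_{j\neq i}(c_i-c_j)$, we have $|\rho_i|=O(\epsilon)|c_i-c_j|$ for $j\neq i$. Hence the discs $\Delta_i=\{u=c_i+\rho_i\tau:|\tau|\leq1\}$ are disjoint.

On the circle $|\tau|=1$ we use the Banach algebra of Laurent series $\sum a_k\tau^k$ with norm $\sum|a_k|$. For an element $\varphi$, write $\varphi=\varphi^++\varphi^-$, where $\varphi^-$ consists of the negative powers. On $\Delta_i$ we have
\[ \Phi=\epsilon W_iD_i^2\,\tau\,\beta_i,\qquad \beta_i=\prod_{j\neq i}\Big(1+\frac{\rho_i\tau}{c_i-c_j}\Big),\qquad\|\beta_i-1\|=O(\epsilon). \]

Our unknown is a tuple $\varphi=(\varphi_1,\ldots,\varphi_N)$ of $\CC^m$-valued Laurent series. Given $\varphi$, set
\[ a(u)=\xi+\sum_j\varphi_j^-\Big(\frac{u-c_j}{\rho_j}\Big),\qquad \eta_i(\tau)=-\epsilon D_i^2\,\tau\,\beta_i\,J\varphi_i^+(\tau). \]
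Then $a$ is holomorphic outside the discs with $a(\infty)=\xi$. The function $\eta_i$ is holomorphic inside $\Delta_i$, with $\eta_i(0)=0$ and $W_i\eta_i=-\Phi J\varphi_i^+$. We wish to glue the meromorphic functions
\begin{equation}
\label{pieces}
\overline H(s,a(u))(\Phi(s,u))\ \text{ outside the discs},\qquad \overline G(b_i,\eta_i(\tau))(\tau/\lambda_i)\ \text{ on }\Delta_i.
\end{equation}

\emph{Matching.} When $\xi$, $\varphi$ and $\epsilon$ are small, both functions take values close to the origin on $\partial\Delta_i$. By (A), they agree there exactly when their projections agree, that is, when
\[ \Phi J\big(a+U(s,a,\Phi)\big)=-\Phi J\varphi_i^++\frac{\lambda_i}{\tau}V(b_i,\eta_i,\lambda_i/\tau). \]
Dividing by $\Phi J$, we can write this as
\begin{equation}
\label{fixedPoint}
\varphi_i=-\xi-\sum_{j\neq i}\varphi_j^-\Big(\frac{u-c_j}{\rho_j}\Big)-U(s,a,\Phi)+\frac{\epsilon}{\tau^2\beta_i}J^{-1}V(b_i,\eta_i,\lambda_i/\tau).
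\end{equation}

On $\partial\Delta_i$, the function $\rho_j/(u-c_j)$ has norm at most $|\rho_j|/(|c_i-c_j|-|\rho_i|)=O(\epsilon)$. So the sum over $j\neq i$ is a linear operator of norm $O(\epsilon)$. Suppose $\max\|\varphi_j\|\leq r$ and $|\xi|\leq r/4$, so that $\|a\|\leq2r$ on each circle. By the Cauchy estimates, the term with $U$ has norm $O(r(r+\epsilon))$ and Lipschitz constant $O(r+\epsilon)$. The last term has norm and Lipschitz constant $O(\epsilon)$.

Choose $r$ small and then $\epsilon$ much smaller, both independent of $s$. The right-hand side of (\ref{fixedPoint}) is then a contraction of the ball of radius $r$. Its unique fixed point is a uniform limit of iterates, so locally it depends holomorphically on $(s,\xi)$.

For this solution the functions (\ref{pieces}) glue, by Morera's theorem, to a meromorphic function $\gamma$ on $\PP^1$. It is a rational curve in the fiber of $\XX$ over $s$, with $\gamma(\infty)=\theta(s,\xi)$.

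\emph{The denominator.} On $\Delta_i$, the denominator in (\ref{pieces}) is
\[ d_i(\tau)=q(b_i,\eta_i(\tau))(\tau/\lambda_i). \]
Since $q$ is monic with bounded coefficients and $\lambda_i$ is small, $d_i/(\tau/\lambda_i)^e$ is close to $1$ for $1/2\leq|\tau|\leq1$. Thus $d_i$ has exactly $e$ zeros, all with $|\tau|<1/2$.

Outside the discs, $|a|\leq2r$ by the maximum principle, and the denominator is $q_H(s,a(u))(\Phi(s,u))$. On each $\partial\Delta_i$ it is close to the nonzero number $q_H(s,0)(0)$, and at infinity it is asymptotic to $u^{Ne_0}$. By the argument principle it has exactly $Ne_0$ zeros. They are uniformly bounded, because at each of them $\Phi$ is a root of a monic polynomial with bounded coefficients.

Let $q_\Gamma(u)$ be the monic polynomial with all these $N(e+e_0)$ zeros, and put $\Gamma=(q_\Gamma,q_\Gamma\gamma)$. This is a based curve in the variable $u$. It is holomorphic in $(s,\xi)$, since the power sums of the zeros are contour integrals. By uniqueness of the fixed point, it does not depend on the ordering of the $b_i$.

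The roots of $q_\Gamma$ are bounded, and $\gamma$ is bounded on a fixed large circle. So the coefficients of $\Gamma$ are bounded. By Riemann's extension theorem, $\Gamma$ extends across $Z$, and by continuity the extension is a movable family.

\emph{The value at $c_i$.} The function $\kappa_i(\tau)=q_\Gamma(c_i+\rho_i\tau)/d_i(\tau)$ is holomorphic without zeros for $|\tau|<1$, and
\[ \Gamma(s,\xi)(c_i+\rho_i\tau)=\kappa_i(\tau)\,G(b_i,\eta_i(\tau))(\tau/\lambda_i). \]
Setting $\xi=0$ and $\tau=0$ gives the required identity away from $Z$, with $\kappa(b_i)=\kappa_i(0)$.

Now let $b$ be any point with $W(b)D(b)\neq0$, and let $b_i$ vary near $b$. Then $|\rho_i|$ and $|\lambda_i|$ are bounded below. The zeros of $q_\Gamma$ are bounded and avoid $1/2\leq|\tau|\leq1$. Hence $\kappa_i$ and $1/\kappa_i$ are uniformly bounded on $|\tau|=3/4$, and so also at $\tau=0$. Therefore $\kappa$ and $1/\kappa$ extend holomorphically to $b$.
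\end{proof}

\section{Proof of Main Result}

For a Stein compact $K$, let $\EE(K)\subset\OO(K)^{n+1}$ be the set of vectors $\chi G^0$, where $\chi\in\OO(K)$ and $G$ is a movable family over $K$. All such vectors satisfy the equations $F_i=0$. The following is the inductive step.

\begin{proposition}
\label{extension}
Let $K\subset L$ be Stein compacts. Then every element of $\EE(K)$ is a uniform limit on $K$ of elements of $\EE(L)$.
\end{proposition}
\begin{proof}
We may enlarge $L$ and assume that it is connected. By the Oka--Weil theorem, it suffices to approximate the end of a movable family $G$ over $K$.

First we make $G$ algebraic over $L$. By Lemma \ref{popescu}, $G$ is the image of some $\GG\in Q_e(C)$ with $\pr\overline\GG(\infty)=\xi$, under a map
\[ C=\OO(L)[\xi][y,z]/(P)\longrightarrow\OO(K\times0), \]
where $\det(\partial P/\partial z)$ is invertible in $C$. These data are finitely presented, so $C$ and $\GG$ are defined over $\OO(\Omega)$ for a connected Stein neighborhood $\Omega$ of $L$.

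Approximate $y(s,0)$ on $K$ by $y^*\in\OO(S)^a$. By the implicit function theorem, there is $z^*\in\OO(K)^b$ close to $z(s,0)$ which solves $P=0$ at $\xi=0$, $y=y^*$. The algebra $C^*=C/(y-y^*)$ is \'etale over $\OO(\Omega)[\xi]$, and $z^*$ is an $\OO(K)$-point $o$ of it over $\xi=0$. The vector $Y^*=\GG_o(0)$ is as close to $G^0$ as we like. The point $\overline\GG_o(\infty)$ is close to the origin and has projection $0$, so it equals $0$ by (A). It now suffices to approximate $Y^*$.

Next we introduce the conjugates. The subalgebra of $\Mer(K)$ generated over $\Mer(\Omega)$ by $z^*$ is finite \'etale. Choose a primitive element $\omega$ whose monic minimal polynomial has coefficients in $\OO(\Omega)$. Let $\pi:B\to\Omega$ be the normalization of the zero set of this polynomial in $\Omega\times\CC$. Then $B$ is Stein, and $z^*$ is a tuple of meromorphic functions on $B$ satisfying the same algebraic relations as in $\Mer(K)$.

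Being integral, $\omega$ is holomorphic near $K$, so it defines a section $\sigma$ of $\pi$ over a neighborhood of $K$. Since $B$ is normal, the image of $\sigma$ is open and closed in the preimage of that neighborhood. By minimality of the polynomial, every component of $B$ meets $\sigma(K)$.

We choose two functions on $B$. The coherent ideal of denominators of $z^*$ is the unit ideal along $\sigma(K)$. By Cartan's theorems, we can write $1=\sum a_jw_j$ near $\sigma(K)$, with the $w_j$ global sections of this ideal. Approximating the $a_j$ by global functions gives $w\in\OO(B)$ such that $wz^*$ is holomorphic and $w$ has no zeros on $\sigma(K)$.

Also, $\pi^{-1}(K)$ is $\OO(B)$-convex. So there is $c\in\OO(B)$ which is close to $0$ on $\sigma(K)$ and close to $1$ on the rest of $\pi^{-1}(K)$. The associated function $D$ has no zeros on $\sigma(K)$. In particular, $w$ and $D$ are nonzero on every component of $B$.

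Lemma \ref{etaleMovable}, applied to the base change of $C^*$, gives a weakly movable family over $B$ of weight $w^k$. Its end along $\sigma$ is a unit times $Y^*$. Proposition \ref{gluing} then gives a movable family $\Gamma$ over $L$ and a unit $\kappa\in\OO(K)$ with
\[ Y^*(s)=\kappa(s)^{-1}\,\Gamma(s,0)\big(c(\sigma(s))\big)\qquad\text{for } s\in K. \]
Approximate $\kappa^{-1}$ and $c\circ\sigma$ on $K$ by $\chi,c^*\in\OO(S)$. The translated family $\Gamma(s,\xi)(v+c^*(s))$ is movable over $L$, and $\chi$ times its end is as close to $Y^*$ as we like.
\end{proof}

\begin{corollary}
\label{globalLimit}
Every element of $\EE(K)$ is a uniform limit on $K$ of vectors $Y\in\OO(S)^{n+1}$ with $F_i(Y)=0$ for all $i$.
\end{corollary}
\begin{proof}
Apply Proposition \ref{extension} along an exhaustion of $S$, with summable errors.
\end{proof}

The change of coordinates in Section \ref{handleSection} is given by a matrix over $\Mer(S)$, which we may scale to be holomorphic. It therefore suffices to prove both theorems in the new coordinates.

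\begin{proof}[Proof of Theorem \ref{rungeTheorem}]
By Corollary \ref{globalLimit}, we need only show that $y$ has a coordinate vector in $\EE(K)$. For this we may assume that $K$ is connected and that $y\neq x$; the point $x$ itself is the end of the family $(1,\theta)$ of degree $0$.

By Theorem \ref{kollarLarge}, there is a free curve $\gamma$ over $\Mer(K)$ with $\gamma(\infty)=x$ and $\gamma(0)=y$. Evaluation at $\infty$ is smooth at $\gamma$. So there is an affine subvariety of $Q_e$ through $\gamma$, defined over $\Mer(K)$, on which $\xi=\pr\overline G(\infty)$ is \'etale.

After clearing denominators, Lemma \ref{etaleMovable} gives a weakly movable family over a neighborhood of $K$ whose end represents $y$. Apply Proposition \ref{gluing} with $N=1$ and $c=0$. The end of the resulting movable family also represents $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainTheorem}]
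By spreading out, choose $h\neq0$ so that the part $\XX^\circ$ of $\XX$ over $\{h\neq0\}$ is smooth with rationally connected fibers \cite[IV.3.11]{KollarBook}, and so that the change of coordinates identifies it with the given model there. We apply the preceding results over the Stein manifold $T=S\times\CC^m$.

Let $p\in\XX^\circ$ lie over $s_p$. Choose a very free curve in the fiber sending $\infty$ to the origin and $0$ to $p$. At this curve, evaluation at $\infty$ and $0$ is a submersion from the relative space of maps to $\XX^\circ\times_S\XX^\circ$. A local section of this submersion gives a movable family $G_p$ over $L_p\times\Delta$, where $L_p$ is a small Stein compact neighborhood of $s_p$ and $\Delta\subset\CC^m$ is a closed polydisc. We can arrange that $G_p^0$ has no zeros, and that $(s,t)\mapsto(s,[G_p^0(s,t)])$ is an open embedding near $L_p\times\Delta$ taking $(s_p,0)$ to $p$.

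By the Cauchy estimates and the inverse function theorem, there are a neighborhood $U_p$ of $p$ and a number $0<\delta_p<1$ with the following property. If $Y$ is holomorphic, satisfies the equations $F_i=0$, and is within $\delta_p$ of $G_p^0$ on $L_p\times\Delta$, then every point of $U_p$ is the image of a point where $(s,[Y])$ is a local biholomorphism. Choose points $p_1,p_2,\ldots$ such that the $U_{p_\nu}$ cover $\XX^\circ$.

We construct Stein compacts $K_\nu$ exhausting $T$ and vectors $Y_\nu\in\EE(K_\nu)$, starting from $K_0=\emptyset$. Given $K_{\nu-1}$, translate the compact set $L_{p_\nu}\times\Delta$, together with its family, far in the direction of the coordinate $t_1$. Then $t_1$ maps the translate and $K_{\nu-1}$ into disjoint closed discs, so their union is a Stein compact. On this union, $Y_{\nu-1}$ and the translate of $G_{p_\nu}^0$ define an element of $\EE$.

Take a large Stein compact $K_\nu$ containing the union in its interior. By Proposition \ref{extension}, choose $Y_\nu\in\EE(K_\nu)$ approximating this element within $2^{-\nu-1}\min(\delta_{p_1},\ldots,\delta_{p_\nu})$.

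The $Y_\nu$ converge locally uniformly to a holomorphic map $Y$ on $T$ with $F_i(Y)=0$. On the $\nu$-th translated compact set, $Y$ is within $\delta_{p_\nu}$ of the prescribed end. So $Y$ has the required property.
\end{proof}

\begin{proof}[Proof of Corollary \ref{densityCor}]
Let $P$ be a form of positive degree with coefficients in $\OO(S)$, and suppose $P(Y)=0$. Then $P$ vanishes on $\XX^\circ$, so $P(1,\theta)=0$. Thus $P$ vanishes on the formal neighborhood of $x$, and hence on $X$. This proves (1).

For constant $t$, the vector $Y(\cdot,t)$ is either zero or represents a point of $X(\Mer(S))$. A form vanishing at all rational points therefore satisfies $P(Y)=0$, which proves (2).

For (3), represent the given jets by local sections. By Theorem \ref{mainTheorem}, these have the form $f(s,t_i(s))$ for germs $t_i$ at $s_i$. By Cartan's Theorem B, there is a holomorphic map $t:S\to\CC^m$ agreeing with each $t_i$ to the required order. The point $[Y(s,t(s))]$ has the given jets.
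\end{proof}

\begin{proof}[Proof of Corollary \ref{hypersurfaceCor}]
The generic hypersurface through the fixed point is smooth and Fano, so Theorem \ref{mainTheorem} applies. The constructions in Proposition \ref{adapted} can be carried out over the field of rational functions on $S$, with polynomial denominators. So $h$ can be taken to be a polynomial.
\end{proof}

\section{Conclusion}

We have answered the density half of Question \ref{mainQuestion} for fields of meromorphic functions on Stein manifolds, and the unirationality half with meromorphic maps in place of rational ones. The algebraic question is not settled by these arguments. The obstacle is visible at the end of the proof of Proposition \ref{extension}. The function $c\circ\sigma$ is only algebraic, and it must be approximated more closely as $L$ grows, so we obtain no bound on degrees.

The argument also uses very free curves in an essential way. It says nothing about the Calabi--Yau range left open in \cite{RY}, including the Clemens Conjecture. Finally, it would be interesting to know whether $\{h=0\}$ can be replaced by the set where the fiber is singular or the given section is undefined.

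\end{document}
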